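\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{convention}{Convention}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bd}{\partial}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cart}{\mathbf{a}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sh}{Sh}

\title[Critical exponents and the bottom of the spectrum]{Critical exponents and the bottom of the spectrum for covers of a closed nonpositively curved manifold}
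\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of nonpositive curvature, of any rank. We prove that for every cover of $M$, the difference between the topological entropy of the geodesic flow on $M$ and the critical exponent of the cover is comparable to the bottom of the Laplace spectrum of the cover, with constants depending only on $M$. In particular, the two exponents agree exactly when the cover is amenable.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\G\backslash X$ be a closed connected Riemannian manifold of nonpositive sectional curvature, with universal cover $X$. For a subgroup $H\le\G$, write $\delta_H$ for the critical exponent of its Poincar\'e series and $\lambda_0(H)$ for the bottom of the $L^2$-spectrum of $H\backslash X$. The number $h=\delta_\G$ is the topological entropy of the geodesic flow on $M$ \cite{manning}. When $X$ is a real hyperbolic space, the formula of Elstrodt, Patterson, and Sullivan \cite{sullivan} gives $\lambda_0(H)=\delta_H(h-\delta_H)$ whenever $\delta_H\ge h/2$. We show that, up to constants, this relation holds in variable curvature and in every rank.

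\begin{maintheorem}\label{main}
Let $M=\G\backslash X$ be a closed Riemannian manifold of nonpositive curvature. There is a constant $C=C(M)$ such that every subgroup $H\le\G$ satisfies
\[
C^{-1}\lambda_0(H)\le h-\delta_H\le C\lambda_0(H).
\]
\end{maintheorem}

Recall that $H$ is \emph{co-amenable} in $\G$ if $\G/H$ carries a $\G$-invariant mean.

\begin{maincorollary}\label{criterion}
Let $M=\G\backslash X$ be a closed Riemannian manifold of nonpositive curvature. A subgroup $H\le\G$ has $\delta_H=h$ if and only if it is co-amenable. If $\G$ has property~(T), then $\delta_H$ is bounded away from $h$ over all subgroups of infinite index.
\end{maincorollary}

The amenability criterion goes back to Grigorchuk \cite{grigorchuk} and Cohen \cite{cohen} for free groups and to Brooks \cite{brooks85} for Kleinian groups. It was extended in negative curvature by Roblin \cite{roblin}, Stadlbauer \cite{stadlbauer}, and Dougall and Sharp \cite{ds}. Coulon, Dal'Bo, and Sambusetti \cite{cds} proved it for all subgroups of hyperbolic groups, and Coulon, Dougall, Schapira, and Tapie \cite{cdst} for strongly positively recurrent actions on Gromov hyperbolic spaces. Beyond hyperbolicity, equality of exponents for co-amenable normal subgroups was obtained by Coulon \cite{coulon} in the presence of a contracting element, and was studied on higher rank symmetric spaces in \cite{gt,dot}. On symmetric spaces there are also exact formulas and inequalities for $\lambda_0$ in terms of critical exponents \cite{corlette,leuzinger,az}. Theorem~\ref{main} needs neither hyperbolicity nor homogeneity, it applies to all subgroups, and it determines the size of the gap.

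The proof compares orbit counting with a random walk on $\G$. In the locally symmetric case Brownian motion supplies the walk. In rank one we construct it.

\begin{maintheorem}\label{main walk}
Let $M=\G\backslash X$ be a closed rank one manifold of nonpositive curvature and dimension at least two. There is a probability measure $\mu$ on $\G$, with a finite exponential moment and with support generating $\G$ as a group, that admits a stationary probability measure on $\bd X$ with continuous density relative to the Patterson-Sullivan measure.
\end{maintheorem}

The idea of subtracting translated densities one at a time is due to Connell and Muchnik \cite{cm}, who worked in hyperbolic spaces. Li obtained exponential moments for convex cocompact Kleinian groups in the appendix to \cite{lnp}. When there are flats we can subtract only at times when a ray follows a fixed rank one axis, and we use Knieper's uniqueness theorem for the measure of maximal entropy \cite{knieper} to show that such times are frequent. Our arguments use Jacobi fields and rank rigidity, so they do not cover singular CAT(0) spaces.

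\section{Random walks on coset spaces}

\begin{convention}
The letters $C,c$ denote positive constants that may change from line to line. They never depend on the subgroup $H$ or on a representation. We write $A\asymp B$ if $cB\le A\le CB$.
\end{convention}

\subsection{The spectral gap}

Fix $o\in X$, and put $|g|=d(o,go)$ and $B(t)=\{g\in\G:|g|\le t\}$. Then $\delta_H=\limsup_{t\to\infty}\frac1t\log\#(H\cap B(t))$, and $\#B(t)=e^{ht+o(t)}$ by \cite{manning}. Let $S$ be a finite symmetric generating set of $\G$. Its word length satisfies $|g|_S\asymp|g|$.

For a vector $u$ in an orthogonal representation $\pi$ of $\G$, set
\[
\En(u)=\sum_{s\in S}\norm{\pi(s)u-u}^2,
\qquad\text{so that}\qquad
\norm{\pi(g)u-u}\le|g|_S\,\En(u)^{1/2}.
\]
Let $\kappa(H)$ be the infimum of $\En$ over the unit vectors of $\ell^2(\G/H)$. It suffices to consider nonnegative, finitely supported vectors. The next lemma is a standard discretization.

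\begin{lemma}[cf.~\cite{brooks81}]\label{discretize}
We have $\lambda_0(H)\asymp\kappa(H)$.
\end{lemma}

\begin{proof}
Choose a smooth, compactly supported $\chi\ge0$ on $X$ with $\sum_g\chi(g^{-1}x)=1$. Given a finitely supported $\phi\ge0$ on $\G/H$, the function $f(x)=\sum_g\phi(g^{-1}H)\chi(g^{-1}x)$ descends to $H\backslash X$. It satisfies $\int f^2\ge c\norm{\phi}^2$. Since the gradients of the translates of $\chi$ sum to zero, it also satisfies $\int|\nabla f|^2\le C\En(\phi)$. Hence $\lambda_0(H)\le C\kappa(H)$.

Conversely, take a ball $D\subset X$ with $\G D=X$. Given $f\in C_c^\infty(H\backslash X)$, let $\phi(g^{-1}H)$ be the mean of the lift of $f$ over $gD$. The Poincar\'e inequality on a ball containing $D\cup SD$ gives $\En(\phi)\le C\int|\nabla f|^2$ and $\int f^2\le C\norm{\phi}^2+C\int|\nabla f|^2$. This proves $\kappa(H)\le C\lambda_0(H)$ when $\lambda_0(H)$ is small. Otherwise use $\kappa(H)\le2\#S$.
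\end{proof}

We have $\kappa(H)=0$ exactly when $H$ is co-amenable. If $H$ has infinite index, then $\ell^2(\G/H)$ has no nonzero invariant vector, so property~(T) bounds $\kappa(H)$ from below. Thus Theorem~\ref{main} implies Corollary~\ref{criterion}.

\subsection{Adapted walks}

Let $\mu$ be a probability measure on $\G$. Write $Z_n$ for the product of the first $n$ terms of a sequence of independent steps of law $\mu$, with $Z_0=1$. The law of $Z_n$ is the convolution power $\mu^n$, and $G=\sum_{n\ge0}\mu^n$ is the Green function. Let $N_t$ be the first $n$ with $|Z_n|\ge t$. For a function $f$ on $\G$, put $\check f(g)=f(g^{-1})$ and $\pi(f)=\sum_gf(g)\pi(g)$.

\begin{definition}\label{adapted}
We call $\mu$ \emph{adapted} if it has the following three properties.
\begin{enumerate}
\item[(A1)] The measure $\mu$ has a finite exponential moment, and the elements $x^{-1}y$ with $x,y\in\supp\mu$ generate $\G$.
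\item[(A2)] There is $a\in(0,1)$ such that for each $\epsilon\in(0,1)$ and all large $t$, all but at most $e^{(h-a\epsilon)t}$ elements $g\in B(t)$ satisfy
\[
\mu^n\big(B(\epsilon t)\,g\,B(\epsilon t)\big)\ge e^{-(h+\epsilon)t}
\quad\text{for some }n\in[at,t/a].
\]
\item[(A3)] There is $C$ such that for all large $t$ there is an event $\Omega_t$ of probability at least $\frac12$ on which $N_t\le Ct$ and $|Z_{N_t}|\le t+C$, and for which the function $f(g)=\Prob(\Omega_t\cap\{Z_{N_t}=g\})$ satisfies
\[
\limsup_{m\to\infty}\norm{(\check f*f)^m}_{4/3}^{1/(2m)}\le Ce^{-ht/4}.
\]
\end{enumerate}
\end{definition}

Property (A2) says that the walk passes near most orbit points with the expected probability. It gives the first inequality of Theorem~\ref{main}, and it remains true if $a$ is decreased. Property (A3) limits the cancellation in long products and gives the second inequality. The absence of a polynomial factor in (A3) is what makes that inequality linear.

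\begin{lemma}\label{basic}
Suppose $\mu$ satisfies \textup{(A1)}.
\begin{enumerate}
\item In every orthogonal representation, $\norm{u}^2-\norm{\pi(\mu)u}^2\ge c\En(u)$. In particular, $\norm{\pi(\mu)}\le e^{-c\kappa(H)}$ on $\ell^2(\G/H)$.
\item For all small $a>0$ and all $t>0$, we have $\Prob(\max_{n\le at}|Z_n|\ge t/4)\le e^{-at}$.
\item Suppose also that $G(\{g:u\le|g|<u+1\})$ is bounded in $u$. Then for all $u,\ell>0$, the probability that $|Z_n|<u$ and $|Z_{n+1}|>u+\ell$ for some $n$ is at most $Ce^{-c\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The left side in (1) equals $\frac12\sum_{x,y}\mu(x)\mu(y)\norm{\pi(x^{-1}y)u-u}^2$, and finitely many of the elements $x^{-1}y$ generate $\G$. Part (2) is the exponential Markov inequality for the sum of the step lengths. The probability in (3) is at most
\[
\sum_{|x|<u}G(x)\,\mu\{y:|y|>u+\ell-|x|\}\le C\sum_{j\ge0}e^{-c(j+\ell)}.\qedhere
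\]
\end{proof}

\subsection{A variance bound}

Our walks need not be symmetric. The next lemma takes the place of symmetry.

\begin{lemma}\label{centered}
If $\mu$ is adapted, then $\sum_g\mu(g)\chi(g)=0$ for every homomorphism $\chi\colon\G\to\R$.
\end{lemma}

\begin{proof}
Otherwise we may assume that the mean $b$ of $\chi$ is positive. At least half of the elements of $B(t)$ satisfy $\chi\le0$. Sum the estimate of (A2) over those that are not exceptional. An element of $\G$ lies in $B(\epsilon t)gB(\epsilon t)$ for at most $(\#B(\epsilon t))^2$ values of $g$, so
\[
\sum_{n\ge at}\Prob\big(\chi(Z_n)\le C\epsilon t\big)\ge e^{-(2h+1)\epsilon t-o(t)}.
\]
For small $\epsilon$ we have $C\epsilon t\le bn/2$ in every term. Cram\'er's bound then shows that the left side is at most $Ce^{-ct}$, with $c$ independent of $\epsilon$. This is a contradiction when $\epsilon$ is small enough.
\end{proof}

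Inequality \eqref{sector} below is a form of the sector condition for centered walks; compare \cite{mathieu}.

\begin{lemma}\label{variance}
Let $\mu$ be adapted, and let $\phi$ be a unit vector in an orthogonal representation $\pi$. Then $\Exp\norm{\pi(Z_n)\phi-\phi}^2\le Cn\En(\phi)$ for all $n$.
\end{lemma}

\begin{proof}
Write $P=\pi(\mu)$. We claim that all vectors $u,v$ satisfy
\begin{equation}\label{sector}
|\ip{(1-P)u}{v}|\le CD,\qquad\text{where }D=\En(u)^{1/2}\En(v)^{1/2}.
\end{equation}
Put $\chi(g)=\ip{\pi(g)u-u}{v}$. Then
\[
\chi(gs)-\chi(g)-\chi(s)=\ip{\pi(s)u-u}{\pi(g^{-1})v-v},
\]
which has absolute value at most $|g|_SD$ for $s\in S$. For a word $w$ in $S$, let $[w]\in\R^S$ count its letters, and define $\Lambda(x)=\sum_sx_s\chi(s)$ on $\R^S$. By induction, $|\chi(w)-\Lambda[w]|\le n^2D$ if $w$ has $n$ letters.

Choose a shortest word $w_g$ for each $g$, and set $\bar x=\sum_g\mu(g)[w_g]$. Let $V\subseteq\R^S$ be spanned by the vectors $[w]$ with $w=1$ in $\G$. A linear functional vanishing on $V$ defines a homomorphism $\G\to\R$, so it vanishes at $\bar x$ by Lemma~\ref{centered}. Hence $\bar x$ is a fixed finite combination of such vectors $[w]$. Since $\chi(1)=0$, we get $|\Lambda(\bar x)|\le CD$. Therefore
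\[
\Big|\sum_g\mu(g)\chi(g)\Big|\le|\Lambda(\bar x)|+D\sum_g\mu(g)|g|_S^2\le CD,
\]
which is \eqref{sector}.

Now let $y=1-\ip{P^n\phi}{\phi}=\frac12\Exp\norm{\pi(Z_n)\phi-\phi}^2$. By Lemma~\ref{basic}(1),
\[
\sum_{j<n}\En(P^j\phi)\le C(1-\norm{P^n\phi}^2)\le2Cy.
\]
So \eqref{sector} and the Cauchy--Schwarz inequality give
\[
y=\sum_{j<n}\ip{(1-P)P^j\phi}{\phi}\le C\big(n\,y\,\En(\phi)\big)^{1/2}.\qedhere
\]
\end{proof}

\section{Review of rank one manifolds}

STANDING HYPOTHESIS: Through Section~\ref{sec: rank one}, assume that $M$ has rank one and dimension at least two.

\subsection{An axis}

A geodesic has \emph{rank one} if it has no nonzero parallel perpendicular Jacobi field. Such a geodesic bounds no flat strip. By \cite{ballmann82}, we have $h>0$, the action of $\G$ on $\bd X$ is minimal, and some $w\in\G$ translates a rank one geodesic $\gamma$ in the positive direction. Take $o=\gamma(0)$, and let $\gamma^\pm$ be the endpoints of $\gamma$. Write $\cl X=X\cup\bd X$. All geodesics have unit speed, and $\xi(t)$ denotes the ray from $o$ to $\xi\in\bd X$.

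\begin{lemma}[Lemmas III.3.1 and III.3.3 of \cite{ballmann}]\label{ballmann}
\mbox{}
\begin{enumerate}
\item If a geodesic $\beta$ bounds no flat strip of width $R>0$, then its endpoints have neighborhoods in $\cl X$ such that every geodesic from one to the other passes within $R$ of $\beta(0)$.
\item Each of $\gamma^+$ and $\gamma^-$ is joined to every other point of $\bd X$ by a geodesic that bounds no flat half-plane.
\item As $n\to\infty$, we have $w^{\pm n}\to\gamma^\pm$ uniformly on compact subsets of $\cl X\setminus\{\gamma^\mp\}$.
\end{enumerate}
\end{lemma}

\subsection{Measures}

Let $b_\xi(x,y)=\lim_{t\to\infty}[d(x,\xi(t))-d(y,\xi(t))]$. The \emph{Patterson-Sullivan measures} $(\nu_x)_{x\in X}$ are finite measures of full support on $\bd X$ with
\[
g_*\nu_x=\nu_{gx}\qquad\text{and}\qquad\frac{d\nu_x}{d\nu_y}(\xi)=e^{-hb_\xi(x,y)}.
\]
Put $\nu=\nu_o$, and let $\Sh(x,R)$ be the set of $\xi$ whose ray from $o$ passes within $R$ of $x$. On this set $b_\xi(o,x)\ge d(o,x)-2R$. The total masses of the $\nu_x$ are bounded by cocompactness, so
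\begin{equation}\label{shadow upper}
\nu(\Sh(x,1))\le Ce^{-hd(o,x)}.
\end{equation}
In the other direction, there is $K_1$ such that $\nu_x(\Sh(x,K_1))\ge c$ for all $x$; see \cite[Proposition 2.3]{knieper} or \cite[Section 5]{ricks}. Hence
\begin{equation}\label{shadow lower}
\nu(\Sh(x,K_1))\ge ce^{-hd(o,x)}.
\end{equation}

\begin{theorem}[Knieper \cite{knieper}]\label{knieper}
The geodesic flow on the unit tangent bundle of $M$ has exactly one invariant probability measure of entropy $h$, and this measure has full support.
\end{theorem}

\section{Markers}

We now single out the places where a ray follows a translate of $\gamma$. We show that nearby rays separate at these places, and that most rays have many of them.

\begin{lemma}\label{jacobi}
There are $T\ge1$ and $r\in(0,\frac1{10})$ with the following property. Let $\beta$ be a geodesic with $d(\beta(s),\gamma(s))\le10r$ for $|s|\le T$, and let $J$ be a perpendicular Jacobi field along $\beta$ whose norm is nondecreasing on $[-T,T]$. Then $|J(T)|\ge2|J(-T)|$.
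\end{lemma}

\begin{proof}
First, for some $T\ge1$ every nonzero such field along $\gamma$ has $|J(T)|>2|J(-T)|$. If not, we find fields $J_n$ with $|J_n(0)|=1$ and $|J_n|\le2$ on $[-n,n]$. A limit of these is a nonzero bounded perpendicular Jacobi field. In nonpositive curvature such a field is parallel, contrary to the choice of $\gamma$.

Fix this $T$. If no $r$ works, take counterexamples with $r\to0$, normalized by $|J(T)|=1$. A limit of these contradicts the strict inequality along $\gamma$.
\end{proof}

For $\alpha>0$ and $R\ge2$, consider the neighborhoods
\[
U^\pm=\{x\in\cl X:d(o,x)>R\text{ and }\angle_o(x,\gamma^\pm)<\alpha\}.
\]

\begin{lemma}\label{neighborhoods}
We can choose $\alpha$, $R$, and $K_0$ so that the following hold.
\begin{enumerate}
\item Every geodesic from $U^-$ to $U^+$ has a parametrization $\beta$ such that $d(\beta(s),\gamma(s))\le r/2$ for $|s|\le T+1$.
\item If $x\in U^-\cap X$, $y\in U^+\cap X$, and $z\in X$, then $[x,z]$ or $[y,z]$ passes within $K_0$ of $o$.
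\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{ballmann}(1), as $U^\pm$ shrink to $\gamma^\pm$, the geodesics joining them pass arbitrarily close to $o$. Their directions there point toward $U^+$, so they converge to $\dot\gamma(0)$. This gives (1).

Each $\zeta\in\bd X$ differs from one of $\gamma^\pm$. By Lemma~\ref{ballmann}(1) and (2), that endpoint and $\zeta$ have neighborhoods such that all geodesics between them meet a fixed bounded set. Finitely many of the neighborhoods of the points $\zeta$ cover $\bd X$, and what they omit is a bounded subset of $X$. This gives (2) for small enough $U^\pm$.
\end{proof}

Fix these choices. Define a function on $\bd X$ and two open sets by
\[
\psi(\xi)=\max\{0,\,1-2\angle_o(\xi,\gamma^+)/\alpha\},\qquad U=\{\psi>0\},\qquad U'=\{\psi>\tfrac12\}.
\]
Define also the semigroup
\[
\Sigma=\{g\in\G:g(U^+\cup\{o\})\subseteq U^+\text{ and }g^{-1}(U^-\cup\{o\})\subseteq U^-\}.
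\]
For $g,g'\in\Sigma$ the segment $[g^{-1}o,g'o]$ passes within $r$ of $o$. Thus
\begin{equation}\label{straight}
|gg'|\ge|g|+|g'|-1\ge|g|+1.
\end{equation}

\begin{lemma}\label{in Sigma}
Suppose $|g|$ is large, and both $\angle_o(go,\gamma^+)$ and $\angle_o(g^{-1}o,\gamma^-)$ are less than $3\alpha/4$. Then $g\in\Sigma$, and $\angle_o(gx,go)\le1/|g|$ for all $x\in U^+$.
\end{lemma}

\begin{proof}
We have $go\in U^+$ and $g^{-1}o\in U^-$. For $x\in U^+$, Lemma~\ref{neighborhoods}(1) shows that the geodesic from $o$ to $gx$ passes within $r$ of $go$. By comparison, $\angle_o(gx,go)\le1/|g|$. Also $d(o,gx)\ge|g|-r$, so $gx\in U^+$. The same argument applies to $g^{-1}$.
\end{proof}

We call $g\in\Sigma$ a \emph{marker} of $\xi\in\bd X$ if $\xi\in gU$, and a \emph{good marker} if $\xi\in gU'$. By Lemma~\ref{neighborhoods}(1), every marker $g$ of $\xi$ satisfies
\begin{equation}\label{follow}
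d\big(\xi(|g|+s),g\gamma(s)\big)\le r\qquad\text{for }|s|\le T.
\end{equation}
Let $n_\xi(u,v)$ be the number of markers $g$ of $\xi$ with $u\le|g|\le v$. By \eqref{follow} and discreteness, $n_\xi(u,u+1)\le C$.

\begin{lemma}\label{contraction}
There is $\theta\in(0,1)$ with the following property. Let $g\in\Sigma$, let $\xi,\xi'\in gU$, let $0\le u\le|g|$, and put $n=n_\xi(u,|g|)$. Then $d(\xi(u),\xi'(u))\le C\theta^n$, and $\angle_x(\xi,\xi')\le C\theta^n$ for every $x$ within $r$ of $\xi(u)$.
\end{lemma}

\begin{proof}
Write $v=|g|$. By \eqref{follow} and convexity, $d(\xi(s),\xi'(s))\le2r$ for $s\le v$. We may assume $v\ge u+3$, since otherwise $n$ is bounded.

Let $\beta_0,\beta_1$ be the rays to $\xi,\xi'$ that start either from $o$ at time $0$, or from $x$ at time $u$. The distance between asymptotic rays does not increase. So in both cases $d(\beta_0(s),\xi(s))\le r$ for $s\ge u$, and $d(\beta_0(v),\beta_1(v))\le6r$. By convexity and angle comparison, it suffices to prove
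\begin{equation}\label{goal}
d(\beta_0(u+1),\beta_1(u+1))\le C\theta^n.
\end{equation}

Let $p(\lambda)$, for $0\le\lambda\le1$, run along $[\beta_0(v),\beta_1(v)]$ at constant speed. Let $\beta_\lambda$ be the ray through $p(\lambda)$ with the same initial point and initial time as $\beta_0$. Then $J_\lambda=\partial_\lambda\beta_\lambda$ is a perpendicular Jacobi field that vanishes initially, so its norm is nondecreasing. The ray $\beta_\lambda$ reaches $p(\lambda)$ after time $v-1$, and there $J_\lambda$ is the perpendicular part of $p'(\lambda)$. Hence $|J_\lambda|\le6r$ up to time $v-1$, and $d(\beta_\lambda(s),\xi(s))\le7r$ on $[u,v-1]$.

Let $g'$ be a marker of $\xi$ whose window $[|g'|-T,|g'|+T]$ lies in $[u+1,v-1]$. By \eqref{follow} and Lemma~\ref{jacobi}, the norm of $J_\lambda$ at least doubles across this window. At least $cn-C$ of these windows are pairwise disjoint. Thus $|J_\lambda(u+1)|\le C2^{-cn}$, and integrating in $\lambda$ gives \eqref{goal}.
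\end{proof}

For $g\in\Sigma$, define
\[
\psi_g(\xi)=\psi(g^{-1}\xi)\,e^{-h(|g|+b_\xi(go,o))},
\qquad\text{so that}\qquad
\psi_g\nu=e^{-h|g|}g_*(\psi\nu).
\]
Then $0\le\psi_g\le1$, and $\psi_g$ vanishes off $gU$. By \eqref{follow}, we have $\psi_g\ge\frac12e^{-hr}$ on $gU'$.

\begin{corollary}\label{oscillation}
Let $g\in\Sigma$ and $\xi,\xi'\in gU$. Then $|\psi(\xi)-\psi(\xi')|\le C\theta^{n_\xi(0,|g|)}$. If $g'$ is a marker of $\xi$ with $|g'|\le|g|$, then $|\psi_{g'}(\xi)-\psi_{g'}(\xi')|\le C\theta^{n_\xi(|g'|,|g|)}$.
\end{corollary}

\begin{proof}
The first claim is Lemma~\ref{contraction} with $u=0$. For the second, put $u=|g'|$ and $x=g'o$. The function $\psi\circ g'^{-1}$ is Lipschitz for $\angle_x$. We also have $b_\xi(x,o)=b_\xi(x,\xi(u))-u$, and likewise for $\xi'$. The gradient of $b_\xi(\cdot,o)$ is the unit vector pointing away from $\xi$, so
\[
|b_\xi(x,o)-b_{\xi'}(x,o)|\le d(\xi(u),\xi'(u))+r\max_{y\in[x,\xi(u)]}\angle_y(\xi,\xi').
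\]
Now apply Lemma~\ref{contraction}.
\end{proof}

Let $m_t(\xi)$ be the number of good markers of $\xi$ in $B(t)$.

\begin{lemma}\label{frequent}
There is $c>0$ such that $\nu\{\xi\in U:m_t(\xi)\le ct\}\le e^{-ct}$ for all large $t$.
\end{lemma}

\begin{proof}
Choose an open neighborhood $O$ of $\dot\gamma(0)$ in the unit tangent bundle of $X$, and a large $t_0$, so that every geodesic $\beta$ with $\dot\beta(0)\in O$ satisfies
\[
d(\beta(0),o)<1,\qquad\beta(\infty)\in U',\qquad\angle_o(\beta(-s),\gamma^-)<3\alpha/4\text{ for }s\ge t_0.
\]
Suppose $\xi\in U$ and $\dot\xi(s)\in gO$ with $s\ge t_0$. Then $go$ is within $1$ of $\xi(s)$. If $t_0$ is large enough, Lemma~\ref{in Sigma} shows that $g$ is a good marker of $\xi$. Hence during $[0,t]$, the vector $\dot\xi$ spends time at most $t_0+1+2m_t(\xi)$ in $\G O$.

If the lemma fails, there are $t_j\to\infty$ such that $E_j=\{\xi\in U:m_{t_j}(\xi)\le t_j/j\}$ has measure greater than $e^{-t_j/j}$. Fix $\epsilon\in(0,1)$ below the injectivity radius of $M$. Take a maximal subset $F_j\subseteq E_j$ for which the points $\xi(t_j)$ are more than $\epsilon$ apart. By \eqref{shadow upper}, we have $\#F_j\ge ce^{(h-1/j)t_j}$. Any two of these rays are exactly $\epsilon$ apart at some time, so they project to separated orbit segments of the geodesic flow on $M$.

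Average the normalized length measure over these segments, and take a weak limit. By the proof of the variational principle \cite[Theorem 8.6]{walters}, the limit is an invariant probability measure of entropy at least $h$. By the first paragraph it vanishes on the image of $O$. This contradicts Theorem~\ref{knieper}.
\end{proof}

\section{Stationarity}

List $\Sigma$ as $g_1,g_2,\dots$ in order of nondecreasing $|g_j|$. For a small $\eta\in(0,1)$, define $R_0=\psi$ and
\[
c_j=\inf_{g_jU}R_{j-1},\qquad R_j=R_{j-1}-\eta c_j\psi_{g_j},\qquad\mu(g_j)=\eta c_je^{-h|g_j|}.
\]
Set $\mu=0$ off $\Sigma$. We have $0\le(1-\eta)R_{j-1}\le R_j\le R_{j-1}$, and $R_j=R_{j-1}$ off $g_jU$. Moreover,
\begin{equation}\label{remainder}
R_j\nu=\psi\nu-\sum_{i\le j}\mu(g_i)\,(g_i)_*(\psi\nu).
\end{equation}

\begin{lemma}\label{decay}
If $\eta$ is small enough, there is $\vartheta<1$ with the following property. If $g_j$ is the $m$th good marker of $\xi$ in our list, then $R_j(\xi)\le C\vartheta^m$.
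\end{lemma}

\begin{proof}
For $\xi'\in g_jU$ we have
\[
R_{j-1}(\xi)-R_{j-1}(\xi')=\psi(\xi)-\psi(\xi')+\eta\sum_{i<j}c_i\big(\psi_{g_i}(\xi')-\psi_{g_i}(\xi)\big).
\]
A term of the sum can be positive only if $g_i$ is a marker of $\xi'$. Suppose $g_i$ is the $n$th such marker, counting backward from $g_{j-1}$. Then
\[
c_i\le R_{i-1}(\xi')\le(1-\eta)^{-n}R_{j-1}(\xi').
\]
So Corollary~\ref{oscillation} gives
\[
R_{j-1}(\xi)-R_{j-1}(\xi')\le C\theta^m+C\eta\sum_{n\ge1}\Big(\frac{\theta}{1-\eta}\Big)^nR_{j-1}(\xi'),
\]
with $C$ independent of $\eta$. Choose $\eta<1-\theta$ so small that the coefficient of $R_{j-1}(\xi')$ on the right is at most $1$. Taking the infimum over $\xi'$, we find $c_j\ge\frac12R_{j-1}(\xi)-C\theta^m$. Since $\psi_{g_j}(\xi)\ge\frac12e^{-hr}$, it follows that
\[
R_j(\xi)\le\vartheta R_{j-1}(\xi)+C\theta^m,\qquad\text{where }\vartheta=1-\tfrac14\eta e^{-hr}>\theta.
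\]
The sequence $R_i(\xi)$ never increases, so iterating over the good markers proves the lemma.
\end{proof}

Fix such an $\eta$, and let $\sigma$ be the probability measure proportional to $\psi\nu$. The next result contains Theorem~\ref{main walk}.

\begin{theorem}[cf.~\cite{cm}]\label{stationary}
The measure $\mu$ is a probability measure satisfying \textup{(A1)}, and $\sum_g\mu(g)g_*\sigma=\sigma$. Its Green function satisfies $G(g)\le Ce^{-h|g|}$.
\end{theorem}

\begin{proof}
Take $j=\#(\Sigma\cap B(t))$. Since $R_j$ vanishes off $U$, Lemmas~\ref{frequent} and~\ref{decay} give $\int R_j\,d\nu\le Ce^{-ct}$. By \eqref{remainder}, we have $0\le1-\mu(B(t))\le Ce^{-ct}$. Hence $\mu$ is a probability measure with a finite exponential moment, and $\sigma$ is stationary.

Next we claim that $s\gamma^+\ne\gamma^-$ for all $s\in\G$. Otherwise $|w^nsw^n|$ is bounded for $n\ge0$, so $sw^js^{-1}=w^{-j}$ for some $j>0$. Since $\gamma$ bounds no flat strip, $s$ then reverses $\gamma$ and fixes a point. This is impossible because the action is free.

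By the claim and Lemma~\ref{ballmann}(3), the elements $g=w^nsw^n$ satisfy $g^{\pm1}o\to\gamma^\pm$ as $n\to\infty$. For large $n$, Lemma~\ref{in Sigma} gives $g\in\Sigma$ and $gU\subseteq U'$. Then $\mu(g)>0$, because $R_j\ge(1-\eta)^j\psi$. Choose one $n$ that works for all $s\in S\cup\{1\}$. The elements $(w^{2n})^{-1}(w^nsw^n)=w^{-n}sw^n$ generate $\G$, which proves (A1).

Finally, let $g\in\Sigma$. By \eqref{straight} the walk visits $g$ at most once, so $G(g)$ is the probability of a visit. Stationarity gives $\sigma=\Exp[(Z_N)_*\sigma]$ for every bounded stopping time $N$. Stopping at the visit to $g$, we obtain $G(g)g_*\sigma\le\sigma$. Hence $G(g)\le\sigma(gU)\le Ce^{-h|g|}$ by \eqref{follow} and \eqref{shadow upper}.
\end{proof}

\section{Adaptedness in rank one}\label{sec: rank one}

\begin{lemma}\label{rank one A2}
The measure $\mu$ satisfies \textup{(A2)}.
\end{lemma}

\begin{proof}
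We may discard the elements of $B(t/2)$. By minimality there is a finite set $F\subset\G$ with $F^{-1}U'=\bd X$. Then $\nu\le C\sum_{x\in F}(x^{-1})_*\sigma$. By \eqref{shadow lower}, for each $g\in B(t)$ there is $x_g\in F$ such that the set $E_g=x_g\Sh(go,K_1)$ has $\sigma(E_g)\ge ce^{-ht}$. No point of $\bd X$ lies in more than $Ct$ of the sets $E_g$.

Let $N=\lceil2t\rceil$, let $\zeta$ have law $\sigma$ and be independent of the walk, and put $\xi=Z_N\zeta$. Then $\xi$ has law $\sigma$. Every element of $\supp\mu$ maps $U$ into $U$, so $Z_1,\dots,Z_N$ are markers of $\xi$.

Take $a<\frac13$ as in Lemma~\ref{basic}(2). Let $\Omega$ be the event that $|Z_n|<t/4$ for $n\le at$, and that each of the first $N$ steps has length at most $\epsilon t/2$. There is $b>0$, independent of $\epsilon$, with $\Prob(\Omega^c)\le e^{-b\epsilon t}$ for large $t$. Therefore all but at most $Cte^{(h-b\epsilon)t}$ elements $g$ satisfy
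\[
\Prob(\Omega\cap\{\xi\in E_g\})\ge\tfrac c2e^{-ht}.
\]

On this event, the ray to $\xi$ passes within bounded distance of $x_ggo$. Let $n$ be the first time with $|Z_n|\ge|x_gg|$. Then $at<n\le N$ by the definition of $\Omega$ and \eqref{straight}. By \eqref{follow}, we have $d(Z_no,x_ggo)\le\epsilon t/2+C$. Thus $Z_n\in B(\epsilon t)gB(\epsilon t)$ for large $t$. There are at most $N$ possible values of $n$, so (A2) follows after decreasing $a$.
\end{proof}

\begin{lemma}\label{rank one A3}
The measure $\mu$ satisfies \textup{(A3)}.
\end{lemma}

\begin{proof}
By \eqref{straight}, we have $N_t\le t+1$ and Lemma~\ref{basic}(3) applies. For an integer $K$, let $\Omega_t$ be the event that the sequence $|Z_n|$ meets $[t,t+K]$, and also meets both $[\ell,\frac54\ell]$ and $[t-\frac54\ell,t-\ell]$ for every integer $\ell$ with $K\le\ell<\frac45t$. We can fix $K$ so that $\Prob(\Omega_t)\ge\frac12$ for all $t$. Let $f$ be as in (A3), and let $A=\supp f\cup\supp\check f$.

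Cut the walk at its visits to these intervals. We find that for each such $\ell$, every $g\in A$ has a factorization $g=xy$ with
\[
\ell\le|y|\le\tfrac54\ell+K+1\qquad\text{and}\qquad|g|\ge|x|+|y|-1,
\]
where one of the points $x^{-1}o$ and $yo$ lies in $U^-$ and the other in $U^+$.

Fix $z\in X$, and put $e(g)=|g|+d(go,z)-d(o,z)\ge0$. We claim that
\begin{equation}\label{lens}
\#\{g\in A:e(g)\le D\}\le Ce^{2hD/3}\qquad\text{for all }D\ge0,
\end{equation}
with $C$ independent of $z$ and $t$. Let $\ell\ge K$ be the least integer with $2\ell-2K_0-1>D$, so that $\ell\le D/2+C$.

Suppose first that $\ell<\frac45t$, and factor $g$ as above. By Lemma~\ref{neighborhoods}(2), the point $xo$ is within $K_0$ of $[o,z]$ or of $[go,z]$. In the second case,
\[
e(g)\ge(|x|+|y|-1)+(|y|+d(xo,z)-2K_0)-d(o,z)\ge2\ell-2K_0-1>D.
\]
So if $e(g)\le D$, then $xo$ is within $K_0$ of $[o,z]$. Since $|x|$ is within $C\ell$ of $t$, there are at most $C\ell$ choices for $x$. The count in \eqref{lens} is therefore at most
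\[
C\ell\cdot\#B(\tfrac54\ell+K+1)\le Ce^{4h\ell/3}.
\]
If $\ell\ge\frac45t$, the same bound holds because $A\subseteq B(t+K)$. This proves \eqref{lens}.

Since $\frac23<\frac34$, we get $\sum_{g\in A}e^{-3he(g)/4}\le C$. Put $W(x)=e^{-3h|x|/4}$. We have $f(g)\le Ce^{-h|g|}$ by Theorem~\ref{stationary}, and $|g|\ge t$ on $A$. Taking $z=xo$ gives
\[
\frac{(f*W)(x)}{W(x)}=\sum_gf(g)\,e^{3h(|g|-e(g))/4}\le Ce^{-ht/4}.
\]
The same holds for $\check f$. Since $W\ge\delta_1$, it follows that $(\check f*f)^m\le(Ce^{-ht/4})^{2m}W$. The left side is supported in $B(2m(t+K))$, and the sum of $W^{4/3}$ over this ball is $e^{o(m)}$. This proves (A3).
\end{proof}

\section{Symmetric spaces}

STANDING HYPOTHESIS: In this section, $X$ is a symmetric space of noncompact type and rank $q$.

Let $\cart(x,y)$ be the vector-valued distance, with values in the closed positive Weyl chamber. It has norm $d(x,y)$ and is Lipschitz in each variable. Let $\rho$ be half the sum of the positive roots with multiplicity, so that $h=2|\rho|$. In polar coordinates the volume has density at most $Ce^{2\ip{\rho}{\cart}}$. Define the symmetric kernel
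\[
\mathcal K(x,y)=(1+d(x,y))^{-(q-1)/2}\,e^{-\ip{\rho}{\cart(x,y)}-|\rho|d(x,y)}.
\]
Write $p_s$ for the heat kernel. We use two known estimates. First, by Anker and Ji \cite[Theorem 4.2.2]{aj}, for $d=d(x,y)\ge1$,
\begin{equation}\label{green}
c\,d^{-C}e^{-hd}\le\int_0^\infty p_s(x,y)\,ds\le C\mathcal K(x,y).
\end{equation}
Second, let $k(x,y)\ge0$ be a kernel depending only on $\cart(x,y)$. By Herz's criterion \cite{herz}, its norm on $L^{4/3}(X)$ is at most its integral against the spherical function of real parameter $\rho/2$. This parameter is regular, so that spherical function is at most $Ce^{-\ip{\rho}{\cart}/2}$; see \cite[Chapter IV, \S6]{helgason} or \cite{npp}. Thus
\begin{equation}\label{herz}
\norm{k}_{L^{4/3}\to L^{4/3}}\le C\int_Xk(o,y)\,e^{-\ip{\rho}{\cart(o,y)}/2}\,dy.
\end{equation}

We discretize Brownian motion in the spirit of Lyons and Sullivan \cite{ls}, using Nummelin's splitting \cite{nummelin}.

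\begin{lemma}\label{brownian}
There is a probability measure $\mu$ on $\G$, with full support and a finite exponential moment, such that $e^{-h|g|-o(|g|)}\le G(g)\le C\mathcal K(o,go)$.
\end{lemma}

\begin{proof}
Let $D$ be a bounded Borel fundamental domain. By the parabolic Harnack inequality \cite{ly}, there is $\eta\in(0,1)$ with $p_1(x,y)\ge\eta\,p_{1/2}(go,y)$ for all $x\in gD$ and $y\in X$.

Let $Y_0$ have density $p_{1/2}(o,\cdot)$. Given $Y_j\in gD$, toss an independent coin with success probability $\eta$. On success, draw $Y_{j+1}$ with density $p_{1/2}(go,\cdot)$. On failure, draw it with density $(p_1(Y_j,\cdot)-\eta\,p_{1/2}(go,\cdot))/(1-\eta)$. Then $(Y_j)$ is a Markov chain with kernel $p_1$.

Let $Z_n$ be the element $g$ at the $n$th success. After that success, the process is the translate by $Z_n$ of a fresh copy of itself. So $(Z_n)$ is a random walk on $\G$, and its step law $\mu$ has full support. The first success time is geometric, and $\Exp\,e^{d(o,Y_j)}\le C^{j+1}$. Splitting according to whether the first success occurs before a small multiple of $u$, we see that $\Prob(|Z_1|>u)$ decays exponentially in $u$.

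For $g\ne1$, the Harnack inequality gives
\[
G(g)=\eta\sum_{j\ge0}\int_{gD}p_{j+1/2}(o,y)\,dy\asymp\int_1^\infty p_s(o,go)\,ds.
\]
Times $s\le1$ contribute at most $Ce^{-c|g|^2}$ to the integral in \eqref{green}, so the lemma follows.
\end{proof}

\begin{lemma}\label{symmetric adapted}
The measure $\mu$ of Lemma~\ref{brownian} is adapted.
\end{lemma}

\begin{proof}
Property (A1) is immediate. Since $\G$ is not amenable, Lemma~\ref{basic}(1) gives $\mu^n(B(t))\le(\#B(t))^{1/2}e^{-cn}$. Together with Lemma~\ref{basic}(2), this shows that for small $a$ and large $t$,
\[
\sum_{n\notin[at,t/a]}\mu^n\big(B(t)\setminus B(t/2)\big)\le e^{-at/2}.
\]
On $B(t)$ we have $G\ge e^{-ht-o(t)}$. So for all but $e^{(h-a/2)t+o(t)}$ elements $g$ of $B(t)\setminus B(t/2)$, at least half of $G(g)$ comes from times in $[at,t/a]$. This gives (A2) after decreasing $a$.

For (A3), put $\omega(\cart)=|\rho||\cart|-\ip{\rho}{\cart}\ge0$. If $\cart$ makes angle $\varphi$ with $\rho$, then $\omega(\cart)\ge c|\cart|\varphi^2$. Polar coordinates therefore give, for all $u\ge0$,
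\begin{equation}\label{shell}
\begin{aligned}
&\int_{u\le d(o,y)\le u+1}\mathcal K(o,y)\,e^{\omega(\cart(o,y))/2}\,dy\\
&\qquad\le C(1+u)^{-(q-1)/2}\int_{u\le|\cart|\le u+1}e^{-\omega(\cart)/2}\,d\cart\le C.
\end{aligned}
\end{equation}
Moving its arguments a bounded distance changes $\mathcal K$ by a bounded factor. So \eqref{shell} verifies the hypothesis of Lemma~\ref{basic}(3), and shows that $\Exp N_t\le G(B(t))\le Ct$. Hence for a large fixed $K$, the event
\[
\Omega_t=\{N_t\le Kt\text{ and }|Z_{N_t}|\le t+K\}
\]
has probability at least $\frac12$.

The corresponding functions $f$ and $\check f$ are at most $C\mathcal K(o,go)$, and are supported where $t\le|g|\le t+K$. Identify functions on $\G$ with functions on $X$ that are constant on each $gD$. Right convolution by $f$ or $\check f$ is then dominated by the kernel $C\mathcal K(x,y)$ restricted to $|d(x,y)-t|\le C$. Since $\ip{\rho}{\cart}/2=h|\cart|/4-\omega(\cart)/2$, estimates \eqref{herz} and \eqref{shell} bound the norm of this kernel on $L^{4/3}$ by $Ce^{-ht/4}$. This proves (A3).
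\end{proof}

\section{Comparison}

We return to an arbitrary closed manifold $M$ of nonpositive curvature. Rank rigidity, together with Eberlein's results on lattices, gives the following description.

\begin{theorem}[Ballmann \cite{ballmann85}, Burns--Spatzier \cite{bs}, Eberlein \cite{eberlein82,eberlein83}]\label{structure}
After replacing $\G$ by a subgroup of finite index, there are splittings
\[
X=\R^d\times X_1\times\dots\times X_k,\qquad\G=\Z^d\times\G_1\times\dots\times\G_k
\]
with the following properties. The group $\G$ acts on $\R^d$ by translations, through a homomorphism $\tau\colon\G\to\R^d$ that maps $\Z^d$ onto a lattice. It acts on $X_i$ through $\G_i$. Each $\G_i\backslash X_i$ is a closed manifold that either is locally symmetric of noncompact type, or has rank one and dimension at least two.
\end{theorem}

Replacing $H$ by a subgroup of finite index changes neither $\delta_H$ nor $\lambda_0(H)$. If $k=0$, then $\G$ is amenable and all terms in Theorem~\ref{main} vanish.

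STANDING HYPOTHESIS: Assume that $\G$ splits as in Theorem~\ref{structure}, with $k\ge1$, and that $S$ is a union of generating sets of the factors.

Write $h_i>0$ for the entropy of the $i$th factor and $B_i(t)$ for its balls. Then $h^2=\sum_ih_i^2$. By Theorem~\ref{stationary} and Lemmas~\ref{rank one A2}, \ref{rank one A3}, and~\ref{symmetric adapted}, each $\G_i$ has an adapted measure $\mu_i$. We may use the same constant $a$ in (A2) for all $i$.

Let $H'$ be the projection of $H$ to $\G'=\G_1\times\dots\times\G_k$, which acts on $X_1\times\dots\times X_k$.

\begin{lemma}\label{flat factor}
We have $\delta_H\le\delta_{H'}$ and $\kappa(H)\le\kappa(H')$.
\end{lemma}

\begin{proof}
The first inequality holds because the fibers of $B(t)\to\G'$ have $O(t^d)$ elements.

For the second, identify $\G'/H'$ with the set of $\Z^d$-orbits in $\G/H$. For $y\in\G/H$, push the uniform probability measure on $\{0,\dots,n\}^d$ forward by $z\mapsto zy$, and let $v_{n,y}\in\ell^2(\G/H)$ be its square root. Since $\Z^d$ is central, $\pi(g)v_{n,y}=v_{n,gy}$. Also $\norm{v_{n,y}-v_{n,zy}}\to0$ for each $z\in\Z^d$.

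Given a finitely supported unit vector $\phi$ on $\G'/H'$, choose a point $y$ in each orbit $\bar y$. The unit vectors $\phi_n=\sum_{\bar y}\phi(\bar y)v_{n,y}$ satisfy $\En(\phi_n)\to\En(\phi)$.
\end{proof}

\begin{lemma}\label{lower}
We have $\kappa(H)\le C(h-\delta_H)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{flat factor} we may assume $d=0$. Since $\kappa(H)$ is bounded, it suffices to prove $\kappa(H)\le C\epsilon$ whenever $h-\delta_H<\epsilon<\epsilon_0$, where $\epsilon_0>0$ depends only on $M$.

By the pigeonhole principle, for arbitrarily large $t$ there are integers $t_i\ge0$ with $\sum t_i^2\le(t+k)^2$ such that
\[
A=H\cap\prod_iB_i(t_i)\qquad\text{has}\qquad\#A\ge e^{(h-\epsilon)t}.
\]
It follows that
\[
(h-\epsilon)t-o(t)\le\sum_ih_it_i\le h(t+k).
\]
So the Cauchy--Schwarz inequality is nearly an equality. If $\epsilon_0$ is small and $t$ is large, this forces $t_i\ge bt$ for all $i$, where $b=\min_ih_i/(2h)$.

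Apply (A2) in each factor with parameter $\epsilon'=2\epsilon/(ab)$. At most $e^{(h-2\epsilon)t+o(t)}$ elements of $\prod B_i(t_i)$ have an exceptional coordinate, so at least half of $A$ has none. Put $E=\prod B_i(\epsilon't_i)$, which has at most $e^{C\epsilon t}$ elements. For each $g\in A$ with no exceptional coordinate, there are $n_i\in[abt,2t/a]$ such that $\mu^{\mathbf n}=\mu_1^{n_1}\otimes\dots\otimes\mu_k^{n_k}$ satisfies
\[
\mu^{\mathbf n}(EgE)\ge e^{-(h+C\epsilon)t}.
\]
Sum over these $g$. There are only polynomially many choices of $\mathbf n$, so for one of them and some $x,y\in E$ we have $\mu^{\mathbf n}(xHy)\ge e^{-C\epsilon t}$.

On the other hand, the operators $\pi(\mu_i)$ on $\ell^2(\G/H)$ are commuting contractions, and $\mu_1\otimes\dots\otimes\mu_k$ satisfies (A1). By Lemma~\ref{basic}(1),
\[
\mu^{\mathbf n}(xHy)=\ip{\pi(\mu^{\mathbf n})\delta_{y^{-1}H}}{\delta_{xH}}\le\norm{\pi(\mu_1\otimes\dots\otimes\mu_k)}^{\min_in_i}\le e^{-c\kappa(H)t}.
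\]
Comparing the two bounds gives $\kappa(H)\le C\epsilon$.
\end{proof}

\begin{lemma}\label{upper}
We have $h-\delta_H\le C\kappa(H)$.
\end{lemma}

\begin{proof}
Since $h-\delta_H\le h$, it suffices to prove $h-\delta_H\le C\epsilon$ whenever $\kappa(H)<\epsilon<\epsilon_0$, where $\epsilon_0>0$ depends only on $M$. Choose a finitely supported unit vector $\phi\in\ell^2(\G/H)$ with $\En(\phi)\le\epsilon$. The function
\[
L(g)=\epsilon^{-1/2}\norm{\pi(g)\phi-\phi}+|\tau(g)|
\]
is symmetric and subadditive on $\G$.

By Lemmas~\ref{centered} and~\ref{variance}, the $\mu_i$-walk satisfies $\Exp L(Z_n)^2\le Cn$. Conditioning on the first time that $L(Z_n)>2u$ gives Ottaviani's inequality
\[
\Prob\Big(\max_{n\le N}L(Z_n)>2u\Big)\cdot\min_{n\le N}\Prob(L(Z_n)\le u)\le\Prob(L(Z_N)>u).
\]
Hence $\max_{n\le N}L(Z_n)\le C\sqrt N$ with probability at least $\frac34$.

Let $t$ be large and put $t_i=h_it/h$, so that $\sum t_i^2=t^2$ and $\sum h_it_i=ht$. Apply (A3) in the $i$th factor at radius $t_i$, and call the resulting function $f_i$. The part of $\Omega_{t_i}$ on which $L(Z_{N_{t_i}})\le C\sqrt t$ has probability at least $\frac14$. Let $\beta_i\le4f_i$ be the law of $Z_{N_{t_i}}$ conditioned on this part, and put $\beta=\beta_1\otimes\dots\otimes\beta_k$. Every $g\in\supp\beta$ satisfies
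\[
\norm{\pi(g)\phi-\phi}^2\le C_1\epsilon t\qquad\text{and}\qquad|g|^2\le Ct+\sum_i(t_i+C)^2\le(t+C_2)^2,
\]
where $C_1$ and $C_2$ depend only on $M$.

Now take $t=1/(C_1\epsilon)$, which is large if $\epsilon_0$ is small. Then $\ip{\pi(\beta)\phi}{\phi}\ge\frac12$. Put $Q=\check\beta*\beta$. The operator $\pi(Q)=\pi(\beta)^*\pi(\beta)$ is positive, so for all $m\ge1$,
\[
\ip{\pi(Q^m)\phi}{\phi}\ge\norm{\pi(\beta)\phi}^{2m}\ge4^{-m}.
\]
Let $F\subset\G$ be a finite set of representatives for $\supp\phi$. Then $\ip{\pi(g)\phi}{\phi}$ vanishes unless $g\in FHF^{-1}$. By H\"older's inequality,
\[
4^{-m}\le Q^m(FHF^{-1})\le\norm{Q^m}_{4/3}\cdot\Big(\#\big(FHF^{-1}\cap B(2m(t+C_2))\big)\Big)^{1/4}.
\]
The norm of $Q^m$ is the product of the norms of its $k$ factors. Take $2m$th roots and let $m\to\infty$. By (A3),
\[
\tfrac12\le Ce^{-ht/4}\,e^{\delta_H(t+C_2)/4}.
\]
Thus $(h-\delta_H)t\le C$, and so $h-\delta_H\le C\epsilon$.
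\end{proof}

Theorem~\ref{main} now follows from Lemmas~\ref{discretize}, \ref{lower}, and~\ref{upper}.

\end{document}
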